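\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ra}{\rightarrow}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal O}

\title[The Zariski Problem over Finite Fields]{The Zariski Problem for
Geometrically Rational Varieties over Finite Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

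\begin{abstract}
Over every finite field we construct a smooth projective, geometrically
rational threefold $X$ which is not rational, although $X \times \P^2$ is.
The construction applies to any perfect field with a quadratic extension, in
any characteristic. Over $\Q$, over $\R$, and over $\F_q$ for
$q \not\equiv 1 \pmod 3$, we obtain explicit examples which are smooth Fano
threefolds of Picard rank one.
\end{abstract}

\maketitle

\section{Introduction}

A variety $X$ over a field $k$ is stably rational if $X \times \P^n$ is
rational for some $n$. The Zariski problem asks whether $X$ must then be
rational. Beauville, Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer
\cite{BCSS} gave two kinds of counterexamples: complex threefolds, and
geometrically rational surfaces over fields which have a Galois extension with
group $S_3$. Shepherd-Barron \cite{SB} showed that $n = 2$ suffices for these
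examples. More recently, Tschinkel and Zhang \cite{TZ} found stably rational
smooth cubic threefolds. The threefolds in these papers are irrational already
over the algebraic closure, while the surfaces depend on a nonabelian Galois
group. Over a finite field there are no such surfaces: Colliot-Th\'el\`ene
\cite{CT} proved that every stably rational surface over a finite field is
rational. This leaves the question of whether, over a finite field, a variety
which is both geometrically rational and stably rational must be rational. We
show that the answer is negative over every finite field, in the smallest
dimension that \cite{CT} allows.

Benoist and Wittenberg \cite{BW} adapted the method of Clemens and Griffiths to
non-closed fields, and used it to prove that certain geometrically rational
conic bundles are irrational. Their obstruction is a quadratic twist of the
Jacobian of a curve. Kuznetsov and Prokhorov \cite{KP} showed, in
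characteristic zero, that a form of Picard rank one of a smooth intersection of
three divisors of bidegree $(1,1)$ in $\P^3 \times \P^3$ is never rational.
Obstructions of this kind do not decide stable rationality. We will see that
both families have stably rational members.

In Section \ref{secChatelet} we give a short proof of the stable rationality
theorem of \cite{BCSS} and \cite{SB} which is valid in every characteristic. In
Section \ref{secJacobian} we put the argument of \cite{BW} in a form which
allows characteristic 2 and a reducible discriminant. The ideas of these two
sections are due to the authors just named. What we add is that their
hypotheses can be met at the same time, by trigonal curves which become cyclic
over a quadratic extension of the constants. This gives Theorem \ref{main}: for
every separable quadratic field extension $K/k$ there is a threefold $X$ over
$k$ such that $X \times \P^2$ is rational, and such that $X$ becomes rational
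over an extension of $k$ exactly when that extension contains $K$.

Section \ref{secFano} contains Theorem \ref{fano}. If $K$ is generated by a
cube root of unity, or if the characteristic is 3, then $X$ can be taken to be
a smooth Fano threefold of Picard rank one, of the type considered in
\cite{KP}. We do not settle the corresponding problem for algebraic tori over
finite fields, which is a case of a conjecture of Voskresenski\u{\i}
\cite{Vos}.

The following notation is fixed throughout.

Varieties are geometrically integral. Unless another field is named, the word
rational refers to the field over which the variety is defined.

For a separable quadratic field extension $K/F$, we write $a \mapsto \bar a$
for its nontrivial automorphism, and put $N(a) = a\bar a$ and
$\Tr(a) = a + \bar a$. The same symbols are used on $K \otimes_F R$, for any
commutative $F$-algebra $R$.

$R_{K/F}$ is the Weil restriction, and $R^{(1)}_{K/F}(\gm)$ is the torus of
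elements of norm one. In an equation $N(w) = f$, the variable $w$ ranges over
the affine plane $R_{K/F}(\A^1)$.

For a scheme $X$ over a perfect field $k$, we write $\overline{X}$ for its base
change to an algebraic closure $\overline{k}$.

The Jacobian $J(C)$ of a smooth projective curve $C$, connected or not, always
carries its principal polarization.

\section{Ch\^atelet Surfaces}
\label{secChatelet}

Let $F$ be a field, $K/F$ a separable quadratic field extension, and
$P \in F[x]$ a monic, irreducible, separable cubic polynomial. Let
$L = F(\theta)$ be generated by a root of $P$, and put $KL = K \otimes_F L$. We
say that $P$ is \emph{adapted} to $K$ if
\begin{equation}
P(x) = (x - \theta)(x - \theta')(x - \overline{\theta'})
\quad \text{for some } \theta' \in KL.
\label{adapted}
\end{equation}
In characteristic different from 2, this means that $K$ is generated by a
square root of the discriminant of $P$. In that case the next proposition is
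the theorem of \cite{BCSS}, with the improvement of \cite{SB}. The proof is a
variant of the torsor computation in those papers.

\begin{proposition}
Suppose that $P$ is adapted to $K$. Let $c \in F^\times$, and let $S$ be the
surface $N(w) = cP(x) \neq 0$. Then $S \times \P^2$ is rational.
\label{chatelet}
\end{proposition}

\begin{proof}
Replacing $x$, $\theta$, $\theta'$, $w$ by $cx$, $c\theta$, $c\theta'$, $cw$,
we may assume that $c = 1$. Put
\[ U = R^{(1)}_{K/F}(\gm), \qquad U' = R_{L/F}\bigl(R^{(1)}_{KL/L}(\gm)\bigr). \]
These are tori of dimensions 1 and 3, and $U \subset U'$. Let
\[ W = \{ (x, \eta) \in \A^1 \times R_{KL/F}(\gm) :
\eta\bar\eta = x - \theta \}. \]
If $(x, w)$ is a point of $S$, then by (\ref{adapted}) the element
$w/(x - \theta')$ has norm $x - \theta$. If $(x, \eta)$ is a point of $W$, then
$N_{KL/K}(\eta)$ has norm $P(x)$. Therefore the formulas
\[ \eta = \frac{ew}{x - \theta'}, \qquad u = \frac{w}{N_{KL/K}(\eta)} \]
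define a morphism
\begin{equation}
S \times U' \ra W \times U, \qquad (x, w, e) \mapsto (x, \eta, u).
\label{iso}
\end{equation}
It is an isomorphism, with inverse given by $w = uN_{KL/K}(\eta)$ and
$e = \eta(x - \theta')/w$. In particular, $W$ is geometrically integral.

We next parametrize $W$. Write $\eta = \lambda + a\theta + b\theta^2$, with
$\lambda$, $a$, $b$ in $R_{K/F}(\A^1)$, and define quadratic forms $q_i(a,b)$
over $F$ by $N(a\theta + b\theta^2) = q_0 + q_1\theta + q_2\theta^2$. The
equation $\eta\bar\eta = x - \theta$ becomes
\[ x = N(\lambda) + q_0, \qquad \Tr(\bar\lambda a) = -1 - q_1, \qquad
\Tr(\bar\lambda b) = -q_2. \]
Where $a\bar b - \bar a b \neq 0$, the last two equations determine $\lambda$,
and the first then determines $x$. So $(x, \eta) \mapsto (a, b)$ is an open
immersion on the open subset of $W$ defined by this inequality.

This subset is not empty. To see this, work over an algebraic closure, and let
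$\theta_1, \theta_2, \theta_3$ be the roots of $P$. Fix $x$ with $P(x) \neq 0$.
The points of $W$ over $x$ are given by $\eta = (p_i)$ and
$\bar\eta = ((x - \theta_i)/p_i)$, for arbitrary nonzero $p_1, p_2, p_3$. The
inequality says that the vectors $(1,1,1)$, $\eta$, $\bar\eta$ are linearly
independent. Their determinant is a combination of the six distinct monomials
$p_i/p_j$, $i \neq j$, with nonzero coefficients. Hence it does not vanish
identically.

It follows that $(x, \eta) \mapsto (a, b/a)$ is a birational map from $W$ to
$R_{K/F}(\gm) \times \A^2$. Now let $U$ act on $S \times U'$ by translation on
the second factor. Under (\ref{iso}), a point $v$ of $U$ acts by
$(x, \eta, u) \mapsto (x, v\eta, v^{-3}u)$. It multiplies $a$ by $v$ and fixes
$b/a$. Taking fields of invariants, we find that $S \times T$ is birational to
$\A^2 \times T'$, where
\[ T = U'/U, \qquad T' = \bigl(R_{K/F}(\gm) \times U\bigr)/U, \]
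and in the second quotient $U$ is embedded by $v \mapsto (v, v^{-3})$. Both $T$
and $T'$ are tori of dimension 2. Every torus of dimension 2 is rational
\cite[Section 4.9]{Vos}, and the proposition follows.
\end{proof}

\section{Intermediate Jacobians}
\label{secJacobian}

For a smooth projective threefold $X$ over a perfect field, let
$A^2(\overline{X})$ be the group of algebraically trivial cycles of codimension
2 on $\overline{X}$, modulo rational equivalence. We will use the following two
known results.

\begin{theorem}[{\cite[Section 2]{BW}}]
Let $X$ be a smooth projective, geometrically rational threefold over a perfect
field $k$. There is a principally polarized abelian variety $J^3(X)$ over $k$,
whose base change to $\overline{k}$ is $J^3(\overline{X})$, with the following
properties.
\begin{enumerate}
\item[i.] $J^3(X)(\overline{k}) = A^2(\overline{X})$ as
$\Gal(\overline{k}/k)$-modules.

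\item[ii.] If $\overline{X}$ is the blow up of a smooth projective threefold
$Y$ along a smooth curve $\Delta$, then
$J^3(\overline{X}) = J^3(Y) \times J(\Delta)$ as principally polarized abelian
varieties. The inclusion of $J(\Delta)$ is induced by sending a point of
$\Delta$ to the exceptional fiber over it.

\item[iii.] If $X$ is rational, then $J^3(X)$ is isomorphic over $k$, with its
polarization, to the Jacobian of a smooth projective $k$-curve, possibly
disconnected.
\end{enumerate}
\label{BW}
\end{theorem}

\begin{theorem}[Torelli's theorem, in the form of \cite{Ser}]
Let $C$ and $C'$ be smooth connected projective curves over an algebraically
closed field, with $C$ non-hyperelliptic of genus at least 3. Every isomorphism
$J(C') \ra J(C)$ of principally polarized abelian varieties is of the form
$e\,g_*$ for a unique sign $e = \pm 1$ and a unique isomorphism
$g: C' \ra C$.
\label{torelli}
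\end{theorem}

The proof of the next proposition follows \cite[Section 3]{BW}.

\begin{proposition}
Let $K/k$ be a quadratic extension of a perfect field, $B$ a smooth projective
rational surface over $k$, and $f \in k(B)^\times$. Suppose that $\dv(f)$
contains with odd multiplicity a smooth, geometrically connected curve $C$ of
genus at least 3, such that $\overline{C}$ is not hyperelliptic. Suppose that
all the other geometric components of $\dv(f)$ are rational curves. Then the
threefold $N(w) = f$ has a smooth projective model, and it is not rational.
\label{irrational}
\end{proposition}

\begin{proof}
After blowing up closed points of $B$, we may assume that $\dv(f)$ has simple
normal crossings over $\overline{k}$. We then blow up the points where two
components of odd multiplicity meet. The new exceptional curves have even
multiplicity. Thus we may assume that $\dv(f) = \Delta - 2D$, where $\Delta$ is
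a smooth curve, and $\overline{\Delta}$ is the disjoint union of $\overline{C}$
and some rational curves.

The function $f$ defines a section $\delta$ of $\cO_B(2D)$ with zero scheme
$\Delta$. Let $\pi: X \ra B$ be the conic bundle $N(w) = \delta s^2$, inside
the bundle of lines in $(K \otimes_k \cO_B(D)) \oplus \cO_B$. It is birational
to our threefold. Over $K$ its equation is
\[ uv = \delta s^2, \]
where $u$ and $v$ are exchanged by conjugation. So $X$ is smooth and
geometrically rational. The formula $[u : s] = [\delta s : v]$ defines a
morphism from $\overline{X}$ to a $\P^1$-bundle $Y$ over $\overline{B}$. In the
charts $u = 1$, $s = 1$, and $v = 1$, one sees that this morphism is the blow
up of the curve $\{u = \delta = 0\} \cong \overline{\Delta}$.

For a point $p$ of $\overline{\Delta}$, let $l_p^+$ and $l_p^-$ be the lines
$u = 0$ and $v = 0$ in the fiber of $\pi$ over $p$. The $l_p^+$ are the
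exceptional fibers of the blow up. Since $A^2(Y) = 0$, Theorem \ref{BW} gives
an isomorphism of principally polarized abelian varieties
\[ \iota: J(\overline{C}) \ra J^3(\overline{X}), \qquad
\sum n_p\, p \mapsto \sum n_p\, l_p^+. \]
All points of $\overline{B}$ are rationally equivalent and $\pi$ is flat, so
the class of $l_p^+ + l_p^-$ does not depend on $p$. Hence
$\sum n_p\, l_p^- = -\sum n_p\, l_p^+$ in $A^2(\overline{X})$ whenever
$\sum n_p = 0$.

Let $\chi: \Gal(\overline{k}/k) \ra \{\pm 1\}$ be the character of $K$. An
element $\sigma$ sends $l_p^+$ to $l_{\sigma p}^+$ if $\chi(\sigma) = 1$, and
to $l_{\sigma p}^-$ otherwise. Therefore
${}^\sigma\iota = \chi(\sigma)\iota$.

Suppose that $X$ is rational. Then $J^3(X) \cong J(C')$ for a smooth projective
$k$-curve $C'$. As the polarized abelian variety $J(\overline{C})$ is
indecomposable, $C'$ has exactly one geometric component of positive genus.
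This component is defined over $k$, and we may replace $C'$ by it. Composing
with $\iota^{-1}$, we obtain a polarized isomorphism
$\gamma: J(\overline{C'}) \ra J(\overline{C})$ such that
${}^\sigma\gamma = \chi(\sigma)\gamma$. Write $\gamma = e\,g_*$ as in Theorem
\ref{torelli}, and choose $\sigma$ with $\chi(\sigma) = -1$. Then
\[ e\,({}^\sigma g)_* = {}^\sigma\gamma = -e\,g_*, \]
which contradicts the uniqueness of the sign.
\end{proof}

\section{The Main Theorem}
\label{secMain}

In this section $k$ is any field, and $K/k$ is a separable quadratic field
extension. We look for a cubic polynomial over $k(t)$ which is adapted to the
constant extension $K(t)$, and which defines a non-hyperelliptic curve. We
begin with a twisted cyclic cover of the line.

\begin{lemma}
There are a morphism $\phi: \P^1 \ra \P^1$ of degree 3 over $k$ and an element
$r \in \PGL_2(K)$ of order 3, such that $\phi \circ r = \phi$ and
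$\bar r = r^{-1}$. The morphism $\phi$ has at most two geometric branch points,
and it can be chosen so that $\infty$ is not one of them.
\label{cover}
\end{lemma}

\begin{proof}
Let $\rho$ be the $K$-automorphism of $K(z)$ with $\rho(z) = 1/(1 - z)$. Let
$\sigma$ be the automorphism which is conjugation on $K$ and sends $z$ to
$1/z$. In every characteristic, $\rho$ has order 3 and
$\sigma\rho\sigma = \rho^{-1}$. Choose $\alpha \in K \setminus k$, and put
\[ x = \frac{\alpha + \bar\alpha z}{1 + z}. \]
Then $K(z) = K(x)$ and $\sigma(x) = x$, so the fixed field of $\sigma$ is
$k(x)$. The fixed field of $\langle \rho, \sigma \rangle$ has index 3 in
$k(x)$. By L\"uroth's theorem it is $k(\phi)$, for some $\phi \in k(x)$ of
degree 3. Define $r$ by $\rho(x) = r(x)$. Then $\phi \circ r = \phi$, and the
relation $\sigma\rho\sigma = \rho^{-1}$ gives $\bar r = r^{-1}$.

Over $K$, the morphism $\phi$ is the quotient by $\langle r \rangle$. So it is
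\'etale away from the fixed points of $r$, of which there are at most two.
Since $\P^1(k)$ has at least three points, we can compose $\phi$ with an
element of $\PGL_2(k)$ so that $\infty$ is not a branch point.
\end{proof}

\begin{theorem}
Let $K/k$ be a separable quadratic extension of fields. There is a threefold
$X$ over $k$ such that:
\begin{enumerate}
\item[i.] $X \times \P^2$ is rational over $k$.

\item[ii.] For any field extension $E$ of $k$, the variety $X_E$ is rational if
and only if $K$ embeds in $E$ over $k$.
\end{enumerate}
If $k$ is perfect, $X$ can be taken to be smooth and projective.
\label{main}
\end{theorem}

\begin{proof}
Take $\phi$ and $r$ as in Lemma \ref{cover}. Choose $\psi \in k[t]$, of degree
$m \geq 3$, which is \'etale over the branch points of $\phi$. In
characteristic $p > 0$ we can take $\psi = t^{p^2} + t$. In characteristic 0 we
can take $\psi = t^3 + a$, where $a \in k$ is not a branch point of $\phi$. Let
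\[ C = \{ (x, t) \in \P^1 \times \P^1 : \phi(x) = \psi(t) \}. \]
At each point of this fiber product one of $\phi$ and $\psi$ is \'etale, so $C$
is smooth. It has bidegree $(3, m)$, so it is geometrically connected, of genus
$2(m - 1) \geq 4$. Its canonical sheaf is the restriction of $\cO(1, m - 2)$,
which is very ample. Thus $C$ is not hyperelliptic over any extension of $k$.

Put $F = k(t)$ and $L = k(C)$. Let $\theta \in L$ be the restriction of $x$,
and let $P \in F[x]$ be its minimal polynomial, which has degree 3. The
elements $\theta$, $r(\theta)$, $r^{-1}(\theta)$ of $K \otimes_k L$ are
distinct, because $\theta$ is transcendental over $k$. Each satisfies
$\phi(x) = \psi(t)$, so they are the roots of $P$. As $\bar r = r^{-1}$, the
last two are conjugate. Hence $P$ is separable and adapted to $K(t)$.

Let $X$ be a threefold over $k$ with the same function field as the $F$-surface
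$N(w) = P(x)$. By Proposition \ref{chatelet}, the function field of
$X \times \P^2$ is purely transcendental over $F$, and therefore over $k$. This
proves i.

If $K$ embeds in $E$, the equation of $X_E$ can be written $uv = P(x)$, and
$X_E$ is rational, with coordinates $t$, $x$, $u$. Otherwise, let $E'$ be the
perfect closure of $E$. Then $K \otimes_k E'$ is a field. The divisor of $P$ on
$\P^1 \times \P^1$ is the sum of $C$ and a combination of fibers of the two
projections. By Proposition \ref{irrational}, $X_{E'}$ is not rational, so
neither is $X_E$. This proves ii. The last assertion also follows from
Proposition \ref{irrational}.
\end{proof}

\begin{corollary}
Over every finite field $\F_q$ there is a smooth projective threefold $X$ such
that $X \times \P^2$ is rational over $\F_q$, and $X$ is rational over
$\F_{q^n}$ if and only if $n$ is even. \hfill $\Box$
\end{corollary}

\section{Fano Threefolds}
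\label{secFano}

The models constructed above are conic bundles, so their Picard rank is at
least 2. We now give examples of Picard rank one. Assume that the quadratic
extension $K/k$ is of one of the following two kinds, and define
$\alpha \in K$ and $\beta \in k$ accordingly.
\begin{enumerate}
\item[a.] The characteristic is not 3, and $K = k(\alpha)$, where
$\alpha^2 + \alpha + 1 = 0$. Put $\beta = 1$.

\item[b.] The characteristic is 3, and $K = k(\alpha)$, where
$\alpha^2 = d \in k$. Put $\beta = 0$.
\end{enumerate}
The binary cubic form
\[ c(x, y) = (x + \beta y)\,N(x + \alpha y) \]
equals $x^3 + y^3$ in case a., and $x^3 - dxy^2$ in case b. Put $\epsilon = 1$
in characteristic 2, and $\epsilon = 0$ otherwise.

Let $X \subset R_{K/k}(\P^3)$ be the common zero scheme of the three hermitian
forms
\begin{align*}
h_1 &= \Tr(\bar v_1 v_2) + N(v_3), \\
h_2 &= \Tr(\alpha \bar v_1 v_2) + \beta N(v_3) - N(v_4), \\
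h_3 &= \Tr(\bar v_1 v_4) + \Tr(\bar v_2 v_3) - \epsilon N(v_4).
\end{align*}
The matrix of $xh_1 + yh_2 - zh_3$ is
\[ H(x,y,z) = \begin{pmatrix}
0 & x + \alpha y & 0 & -z \\
x + \bar\alpha y & 0 & -z & 0 \\
0 & -z & x + \beta y & 0 \\
-z & 0 & 0 & \epsilon z - y
\end{pmatrix}, \]
and its determinant is
\[ Q(x,y,z) = z^4 + (y - \epsilon z)\,c(x, y). \]

\begin{lemma}
The plane quartic $Q = 0$ is smooth.
\label{quartic}
\end{lemma}

\begin{proof}
The only point of the curve with $y = \epsilon z$ is $[1 : 0 : 0]$, and there
$\partial Q/\partial y = 1$. In case b.\ we have
$\partial Q/\partial x = -dy^3$, which is nonzero at all the other points. In
case a.\ we have $\partial Q/\partial x = 3(y - \epsilon z)x^2$. So a singular
point would have $x = 0$, and would give a multiple factor of
$y^4 - \epsilon y^3 z + z^4$. This form is $y^4 + z^4$ in characteristic
different from 2, and $y^4 + y^3z + z^4$ in characteristic 2. Neither has a
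multiple factor.
\end{proof}

\begin{lemma}
$X$ is a smooth Fano threefold of Picard rank one over $k$.
\label{smooth}
\end{lemma}

\begin{proof}
Over an algebraic closure, the column vectors $v$ and $\bar v$ are independent
coordinates on $\P^3 \times \P^3$, and the $h_i$ have bidegree $(1,1)$. Suppose
that their differentials are linearly dependent at a point $(v, \bar v)$ of
$X$. Then there is a nonzero $\lambda = (x,y,z)$ with $H(\lambda)v = 0$ and
$\bar v^{\,t}H(\lambda) = 0$. So $Q(\lambda) = 0$, and the adjugate matrix
$\adj H(\lambda)$ is a multiple, possibly zero, of $v\bar v^{\,t}$. The
derivative of $Q$ at $\lambda$ in a direction $\mu$ is the trace of
$(\adj H(\lambda))H(\mu)$. It is therefore a multiple of
$\bar v^{\,t}H(\mu)v = 0$, which contradicts Lemma \ref{quartic}.

Thus $X$ is a smooth complete intersection of three ample divisors. It is
geometrically connected, and by adjunction its anticanonical sheaf is
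$\cO(1,1)$. By the weak Lefschetz theorem its second $\ell$-adic Betti number
is 2. So the geometric N\'eron--Severi group is spanned over $\Q$ by the two
hyperplane classes. These are exchanged by the Galois group, and the Picard
rank over $k$ is one.
\end{proof}

\begin{theorem}
In cases a.\ and b., the Fano threefold $X$ has properties i.\ and ii.\ of
Theorem \ref{main}. In particular, it is geometrically rational and stably
rational, but not rational.
\label{fano}
\end{theorem}

\begin{proof}
Consider the affine chart $v_2 = 1$. Write $v_4 = x + \alpha t$, where $x$ and
$t$ are coordinates over $k$, and put $s = x + \beta t$. The equations
$h_1 = h_2 = 0$ read
\[ \Tr(\bar v_1) = -N(v_3), \qquad
\Tr(\alpha\bar v_1) = N(v_4) - \beta N(v_3). \]
As the trace form of $K/k$ is nondegenerate, they express $v_1$ as a polynomial
function of $v_3$ and $v_4$. They also give
$\Tr(\bar v_1 v_4) = tN(v_4) - sN(v_3)$. So the remaining equation $h_3 = 0$
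becomes
\[ sN(v_3) - \Tr(v_3) = (t - \epsilon)N(v_4). \]
Where $s \neq 0$, put $w = sv_3 - 1$. Since $sN(v_4) = c(x, t)$, the last
equation is equivalent to
\begin{equation}
N(w) = 1 + (t - \epsilon)\,c(x, t) = Q(x, t, 1).
\label{model}
\end{equation}
Hence $X$ is birational to the threefold (\ref{model}).

Write $Q(x, t, 1) = (t - \epsilon)P(x)$, with $P \in k(t)[x]$ monic of degree
3. By Lemma \ref{quartic}, $P$ is irreducible. If $\theta$ is one of its roots,
the other two are $\alpha\theta$ and $\bar\alpha\theta$ in case a., and
$\theta + \alpha t$ and $\theta + \bar\alpha t$ in case b. So $P$ is separable
and adapted to $K(t)$, and property i.\ follows from Proposition
\ref{chatelet}.

The divisor of $Q(x, t, 1)$ on $\P^2$ is a smooth quartic minus four times a
line. A smooth plane quartic has genus 3 and is not hyperelliptic. Property
ii.\ now follows from (\ref{model}) and Proposition \ref{irrational}, as in the
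proof of Theorem \ref{main}.
\end{proof}

\begin{corollary}
Let $k$ be $\Q$, $\R$, or a finite field $\F_q$ with
$q \not\equiv 1 \pmod 3$. There is a smooth, geometrically rational Fano
threefold of Picard rank one over $k$ which is stably rational and not
rational.
\end{corollary}

\begin{proof}
If $k$ is finite of characteristic 3, it has a quadratic extension, and case
b.\ applies. Otherwise $k$ contains no primitive cube root of unity, and case
a.\ applies.
\end{proof}

\begin{remark}
For $k = \Q$, equation (\ref{model}) is
\[ a^2 - ab + b^2 = tx^3 + t^4 + 1. \]
This threefold is stably rational over $\Q$ and rational over $\Q(\sqrt{-3})$,
but it is not rational over $\R$. For $q \equiv 1 \pmod 3$, Theorem \ref{main}
still provides a counterexample over $\F_q$, but our argument does not provide
one of Picard rank one.
\end{remark}

\end{document}
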